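\documentclass[12pt]{article}

\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cyc}{\langle\sigma\rangle}
\newcommand{\T}{\mathrm{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Dfg}{D^b_{\mathrm{fg}}}

\title{Finiteness of Tate Cohomology for $p$-Adic Groups via Classical Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

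\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a reductive group over a local field $F$ of residual characteristic $p$, and let $\sigma$ be an automorphism of prime order $l$. For $l\neq p$, we show that Tate cohomology takes $l$-modular representations of $G\rtimes\cyc$ of finite length to representations of $G^\sigma$ of finite length, as predicted by Treumann and Venkatesh. We also show that every irreducible representation of $G^\sigma$ occurs in the Tate cohomology of an irreducible representation of $G$. For $l=p$ and $F$ of characteristic zero, we show that Tate cohomology preserves admissibility. The results for $l\neq p$ come from testing on compactly induced classical generators of the bounded derived category, and the same method shows that derived Hecke algebras are Noetherian and finite over their centres.
\end{abstract}

\section{Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$, let $G$ be the group of $F$-points of a connected reductive group $\mathbf G$, and let $k$ be an algebraically closed field of characteristic $l>0$. Suppose that $\sigma$ is an $F$-automorphism of $\mathbf G$ of order $l$, and put $H=G^\sigma$ and $\tG=G\rtimes\cyc$. A smooth representation $\Pi$ of $\tG$ over $k$ has two Tate cohomology groups
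\[
\T^0(\Pi)=\frac{\ker(1-\sigma)}{\im(\nu)},\qquad \T^1(\Pi)=\frac{\ker(\nu)}{\im(1-\sigma)},\qquad \nu=1+\sigma+\dots+\sigma^{l-1},
\]
and these are smooth representations of $H$.

An irreducible admissible representation $\Pi$ of $G$ that is fixed by $\sigma$ extends uniquely to $\tG$. Treumann and Venkatesh \cite{TV16} call an irreducible representation of $H$ \emph{linked} with $\Pi$ if its Frobenius twist is a constituent of some $\T^i(\Pi)$, and they propose linkage as a local form of Langlands functoriality modulo $l$. The first difficulty is one of size, since the restriction of $\Pi$ to $H$ need be neither admissible nor finitely generated. Their conjecture (\cite{TV16}, Section 6.3) thus has two halves. The finiteness half asserts that $\T^i(\Pi)$ is admissible and, in the form considered in \cite{DN25}, of finite length. The functoriality half asserts that linkage agrees with a transfer of Langlands parameters.

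Several cases are known, all with $l\neq p$. Ronchetti \cite{Ron16} treats base change for cuspidal representations of $\GL_n$ of depth zero. Feng proves admissibility \cite{Fen24a}, and proves functoriality for Fargues--Scholze parameters when $l$ exceeds a bound depending on the root data \cite{Fen24b}. Finite length is proved by Dhar and Nadimpalli \cite{DN25} when $\sigma$ is the Galois automorphism of a cyclic base change. For the finite groups of Lie type, see \cite{Cot26}. To our knowledge, finite length has remained open for general $\sigma$, as has admissibility for $l=p$. We prove both.

\begin{theorem*}[Theorems \ref{finite length} and \ref{natural}]
Let $\Pi$ be a smooth representation of $\tG$ over $k$, and let $i\in\{0,1\}$.
\begin{enumerate}
\item Suppose $l\neq p$. If $\Pi$ is finitely generated, or has finite length, then the same is true of the $H$-representation $\T^i(\Pi)$.
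\item Suppose $l=p$ and $F$ has characteristic zero. If $\Pi$ is admissible, then so is $\T^i(\Pi)$.
\end{enumerate}
\end{theorem*}

There is no restriction on $\mathbf G$, on the type of $\sigma$ or on the size of $l$, and $\mathbf G^\sigma$ may be disconnected. As the first part covers all finitely generated representations, we can apply it to projective ones. This shows that the lift proposed by Treumann and Venkatesh always exists.

\begin{theorem*}[Theorem \ref{linkage}]
Suppose $l\neq p$. Every irreducible smooth representation of $H$ is linked with an irreducible $\sigma$-fixed representation of $G$.
\end{theorem*}

Our method comes from Berry \cite{Ber24,Ber25}. For $\GL_n(F)$, she uses Noetherianity and a d\'evissage to show that the bounded derived category of finitely generated unipotent representations is classically generated by a sum of parahoric inductions, even though these are not projective. Her aim is to describe that category by a dg algebra. We instead use such a generator as an induction principle: a finiteness property that passes to cones and direct summands need only be checked on compact inductions, where it becomes a question about finite groups. For this we need a statement with more generators than hers, but valid for all groups and blocks.

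\begin{lemma*}[Theorem \ref{generation}]
Suppose $l\neq p$. The bounded derived category of finitely generated representations of $G$, or of $\tG$, is classically generated by the compact inductions of finite-dimensional representations of compact open subgroups.
\end{lemma*}

For $l=p$ the Noetherian property is no longer available for $G$. We work instead with a compact open subgroup, whose Iwasawa algebra is Noetherian of finite global dimension, and again reduce to finite subgroups by a bounded resolution with induced terms. The resulting localisation statement is a case of Brown's formula in Farrell cohomology (\cite{Bro82}, Chapter X), which was extended to profinite groups in \cite{Sch96}. We prove what we need of it directly.

The induction principle also applies to $\Ext$. When $l$ divides the pro-order of a compact subgroup of $G$, extension groups can be nonzero in infinitely many degrees. The derived Hecke algebras of Venkatesh \cite{Ven19}, and the cohomology of Berry's dg Schur algebra, are of this kind. We extend to all degrees the finiteness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM24}, which concerns degree zero.

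\begin{theorem*}[Theorem \ref{ext} and Corollary \ref{derived hecke}]
Suppose $l\neq p$. For finitely generated representations $M$ and $N$ of $G$ over $k$, the graded space $\Ext^*_G(M,N)$ is finitely generated under the combined action of the Bernstein centre and of finitely many classes in $\HH^*(G,k)$. Every derived Hecke algebra of $G$, over any Noetherian $\Z_l$-algebra, is Noetherian and finite over its centre.
\end{theorem*}

We prove nothing about the functoriality half of the conjecture. For $l=p$, we do not know whether finite length is preserved, and our argument does not apply when $F$ has positive characteristic.

\subsection{Organisation of the Paper}

Section \ref{preliminaries} fixes notation and states the results we quote, and Section \ref{generators} finds the classical generators. We apply them to Tate cohomology in Section \ref{away}, and deduce the existence of linked representations in Section \ref{linked}. Section \ref{at p} treats $l=p$, and is independent of the three sections before it. Finally, Section \ref{ext algebras} concerns $\Ext$ algebras.

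\section{Preliminaries}\label{preliminaries}

All representations are smooth, $\ind$ denotes compact induction, and $\HH^*$ denotes continuous cohomology with discrete coefficients. Except in Section \ref{at p}, we assume that $l\neq p$. We let $R$ be a commutative Noetherian $\Z_l$-algebra, for instance $k$. As $p$ is invertible in $R$, invariants under a pro-$p$ group form an exact functor, and $\ind_K^GR$ is projective for every open pro-$p$ subgroup $K$.

For a representation $M$ of $G$ over $R$, write $Z_M$ for the image of the Bernstein centre in $\End_G(M)$.

\begin{theorem}\label{DHKM}
Let $M$ be a finitely generated representation of $G$ over $R$.
\begin{enumerate}
\item Every subrepresentation of $M$ is finitely generated.
\item $Z_M$ is a finitely generated $R$-algebra, and $M^K$ is a finitely generated $Z_M$-module for every compact open subgroup $K$.
\end{enumerate}
\end{theorem}

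\begin{proof}
See \cite{DHKM24}, Theorem 1.2 and Corollary 1.4.
\end{proof}

\begin{theorem}\label{vigneras}
A representation of $G$ over $k$ has finite length if and only if it is finitely generated and admissible.
\end{theorem}

\begin{proof}
See \cite{Vig96}, II.2.8 and II.5.10.
\end{proof}

\begin{corollary}\label{disconnected}
Theorem \ref{DHKM}(1) and Theorem \ref{vigneras} also hold for $\tG$ and for $H$.
\end{corollary}

\begin{proof}
The identity component of $\mathbf G^\sigma$ is reductive by \cite{PY02}, Theorem 2.1. So each of $\tG$ and $H$ contains the $F$-points of a connected reductive group as an open normal subgroup of finite index. Restriction to such a subgroup preserves and reflects finite generation, admissibility and finite length.
\end{proof}

Let $X$ be the extended Bruhat--Tits building of $G$ (see \cite{Tit79}). It is the product of a polysimplicial complex with a Euclidean space, and we divide the latter into cubes using the lattice through which $G$ translates it. Then $X$ is a contractible regular cell complex of finite dimension, on which $G$ acts with finitely many orbits of cells. The stabiliser of each cell is compact and open, and every compact subgroup stabilises some cell.

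For $\cG$ equal to $G$ or $\tG$, write $D^b(\cG)$ for the bounded derived category of representations over $R$, and $\Dfg(\cG)$ for the full subcategory of complexes with finitely generated cohomology. A subcategory is \emph{thick} if it is full, triangulated and closed under direct summands. A set of objects \emph{classically generates} the smallest thick subcategory containing it.

For a bounded complex $M$ of representations of $\tG$, let $\T^i(M)$ be the cohomology of the total complex of
\[
\cdots\longrightarrow M\xrightarrow{\,1-\sigma\,}M\xrightarrow{\ \nu\ }M\xrightarrow{\,1-\sigma\,}M\longrightarrow\cdots,
\]
where the source of one of the maps $1-\sigma$ is placed in degree zero. This is a representation of $H$ depending only on $i$ modulo $2$, and we put $\T^*=\T^0\oplus\T^1$. Since $M$ is bounded, $\T^*(M)$ vanishes when $M$ is acyclic. Thus the $\T^i$ are defined on $D^b(\tG)$, and send distinguished triangles to long exact sequences. They vanish on representations that are induced, as $\cyc$-modules, from the trivial group.

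\section{Generators of the Derived Category}\label{generators}

In this section $\cG$ is either $G$ or $\tG$.

\begin{definition}
A representation of $\cG$ is \emph{finitely induced} if it is a finite direct sum of representations $\ind_K^{\cG}V$, where $K$ is compact open and $V$ is a representation of $K$ that is finitely generated over $R$.
\end{definition}

\begin{lemma}\label{chains}
There is an exact sequence $0\to C_d\to\dots\to C_0\to R\to0$ of representations of $\cG$ in which each $C_i$ is a direct sum of representations $\ind_K^{\cG}\epsilon$, with $K$ compact open and $\epsilon$ a character with values in $\{\pm1\}$.
\end{lemma}

\begin{proof}
For $G$, take the augmented cellular chain complex of $X$. For $\tG$ we use a device of Serre \cite{Ser71}. Embed $\tG$ in the wreath product $G^l\rtimes\Z/l$, sending $g\in G$ to $(\sigma^{-j}(g))_{j\in\Z/l}$ and $\sigma$ to the cyclic shift. Then $\tG$ acts on the contractible complex $X^l$. The stabiliser of a cell meets $G$ in a compact open subgroup, and so is compact open. Take the augmented cellular chain complex of $X^l$.
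\end{proof}

The next proof is a variant of the usual argument that an identity map factors through a finite stage of a colimit (compare \cite{BV03}, Proposition 2.2.4).

\begin{theorem}\label{generation}
The finitely induced representations classically generate $\Dfg(\cG)$.
\end{theorem}

\begin{proof}
Finitely induced representations are finitely generated, and $\Dfg(\cG)$ is thick by the Noetherian property. It therefore suffices to show that a finitely generated representation $M$ is a direct summand, in $D^b(\cG)$, of a bounded complex of finitely induced representations.

The sequence of Lemma \ref{chains} splits over $R$, so $C_\bullet\otimes_RM$ is a resolution of $M$. Its terms are direct sums of representations $\ind_K^{\cG}(\epsilon\otimes M|_K)$. Finitely many elements of one term involve only finitely many of these summands, and finitely many vectors of $M$ in each. Those vectors have finite orbits under the relevant group $K$. Hence every finitely generated subrepresentation of $C_i\otimes_RM$ lies in a finitely induced subrepresentation.

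By the Noetherian property again, $M$ has a resolution $P_\bullet$, possibly infinite, by finitely generated projective representations. Lift the identity of $M$ to a chain map $f:P_\bullet\to C_\bullet\otimes_RM$. Put $B_i=0$ for $i>d$. By descending induction on $i$, choose a finitely induced subrepresentation $B_i\subseteq C_i\otimes_RM$ containing both $f(P_i)$ and the boundary of $B_{i+1}$. Then $B_\bullet$ is a bounded subcomplex through which $f$ factors. The composite $P_\bullet\to B_\bullet\to M$ is the augmentation of $P_\bullet$, which is an isomorphism in the derived category.
\end{proof}

\section{Tate Cohomology Away from $p$}\label{away}

In this section and the next, we take $R=k$. We begin by computing on the generators.

\begin{lemma}\label{orbits}
Let $K$ be a compact open subgroup of $\tG$. Then $H$ has finitely many orbits on the fixed set $(\tG/K)^\sigma$.
\end{lemma}

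\begin{proof}
A coset $gK$ is fixed exactly when $g^{-1}\sigma g\in K$, and it then determines a conjugacy class of elements of order $l$ in $K$. Suppose that $gK$ and $g'K$ determine the same class. Then $g'ug^{-1}$ centralises $\sigma$ for some $u\in K$. The centraliser of $\sigma$ in $\tG$ is $H\times\cyc$, and $\sigma$ fixes both cosets, so they lie in one $H$-orbit.

It remains to see that $K$ has finitely many classes of elements of order $l$. Let $K_1$ be an open normal pro-$p$ subgroup of $K$, and let $s$ and $s'$ have order $l$ and the same image in the finite group $K/K_1$. Then $\langle s\rangle$ and $\langle s'\rangle$ are Sylow $l$-subgroups of $\langle s\rangle K_1$, so they are conjugate by an element of $K_1$. This conjugation does not change images in $K/K_1$, so it takes $s$ to $s'$.
\end{proof}

\begin{lemma}\label{tate of induced}
If $M$ is a finitely induced representation of $\tG$, then $\T^*(M)$ is finitely generated over $H$.
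\end{lemma}

\begin{proof}
We may assume that $M=\ind_K^{\tG}V$. Then $M=\bigoplus_{x\in\tG/K}V_x$, where each $V_x$ is finite-dimensional and $gV_x=V_{gx}$. The free orbits of $\sigma$ contribute nothing to Tate cohomology, so
\[
\T^*(M)=\bigoplus_{x\in(\tG/K)^\sigma}\T^*(V_x).
\]
These summands are finite-dimensional, and $H$ permutes them with finitely many orbits by Lemma \ref{orbits}.
\end{proof}

\begin{proposition}\label{tate fg}
For every $M$ in $\Dfg(\tG)$, the $H$-representation $\T^*(M)$ is finitely generated.
\end{proposition}

\begin{proof}
By Corollary \ref{disconnected}, the finitely generated representations of $H$ are closed under subquotients and extensions. By the long exact sequence, the objects $M$ for which $\T^*(M)$ is finitely generated thus form a thick subcategory of $D^b(\tG)$. It contains the finitely induced representations by Lemma \ref{tate of induced}, so Theorem \ref{generation} applies.
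\end{proof}

The following is Feng's admissibility result \cite{Fen24a}. We include a proof to make clear that it holds in our generality.

\begin{lemma}\label{admissible}
If $\Pi$ is an admissible representation of $\tG$, then $\T^i(\Pi)$ is admissible.
\end{lemma}

\begin{proof}
Let $K$ be a $\sigma$-stable open pro-$p$ subgroup of $G$. The groups $K^\sigma$ form a basis of neighbourhoods of the identity in $H$. It is therefore enough to show that $\T^i(\Pi)^{K^\sigma}$ lies in the image of the finite-dimensional space $\T^i(\Pi^K)$.

We have $\T^i(\Pi)^{K^\sigma}=\T^i(\Pi^{K^\sigma})$ by exactness. Moreover, $\Pi^{K^\sigma}$ is the union of the $\Pi^J$ with $J=K^\sigma K'$, where $K'$ runs over the $\sigma$-stable open normal subgroups of $K$. Fix such a $J$. If a coset $xJ\subseteq K$ is $\sigma$-stable, then $\sigma$ has a fixed point in each of the finite sets $xJ/K''$, for $K''\subseteq K'$ open, normal in $K$ and $\sigma$-stable, because their orders are powers of $p$. By compactness $xJ$ meets $K^\sigma$, so $xJ=J$.

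Hence $\sigma$ acts freely on the nontrivial cosets in $K/J$. The map $\sum_{x\in K/J}x:\Pi^J\to\Pi^K\subseteq\Pi$ is thus the sum of the inclusion $\Pi^J\to\Pi$ and of maps of the form $\sum_{j}\sigma^jx\sigma^{-j}$. Each of the latter factors through the induced module $k\cyc\otimes\Pi^J$, and so is zero on Tate cohomology. It follows that $\T^i(\Pi^J)\to\T^i(\Pi)$ factors through $\T^i(\Pi^K)$.
\end{proof}

\begin{theorem}\label{finite length}
Let $\Pi$ be a representation of $\tG$ over $k$. If $\Pi$ is finitely generated, or has finite length, then the same is true of $\T^0(\Pi)$ and $\T^1(\Pi)$ as representations of $H$.
\end{theorem}

\begin{proof}
The first case is Proposition \ref{tate fg}. The second follows from it by Lemma \ref{admissible} and Corollary \ref{disconnected}.
\end{proof}

\section{Linked Representations}\label{linked}

An irreducible representation of $H$ is easily found in the Tate cohomology of a large representation of $\tG$. We shall cut this representation down to finite length using the Bernstein centre, which Feng \cite{Fen24a,Fen24b} also uses to construct lifts. Proposition \ref{tate fg} is what ensures that nothing is lost, through the following form of the Artin--Rees lemma.

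\begin{lemma}\label{artin rees}
Let $N$ be a finitely generated representation of $H$ with a commuting action of a commutative $k$-algebra $A$. Let $S$ be a simple subquotient of $N$ for the combined action, and let $z\in A$ annihilate $S$. Then $S$ is a subquotient of $N/zN$.
\end{lemma}

\begin{proof}
Write $S=N_1/N_2$, so that $zN_1\subseteq N_2$. The subrepresentations $\{x\in N: z^ax\in N_1\}$ increase with $a$, so they are constant from some value $a$ onwards. For this $a$ we have $z^{a+1}N\cap N_1\subseteq zN_1\subseteq N_2$. Thus $S$ is a subquotient of $N/z^{a+1}N$, which has a finite filtration by quotients of $N/zN$.
\end{proof}

\begin{theorem}\label{linkage}
Let $\pi$ be an irreducible representation of $H$. There is a representation $\Pi$ of $\tG$, irreducible as a representation of $G$, such that $\pi$ is a constituent of $\T^*(\Pi)$. Consequently every irreducible representation of $H$ is linked with some irreducible $\sigma$-fixed representation of $G$.
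\end{theorem}

\begin{proof}
Choose a $\sigma$-stable open pro-$p$ subgroup $K$ of $G$ with $\pi^{K^\sigma}\neq0$, and let $M=k[G/K]$ with its natural action of $\tG$. Then $\T^0(M)=k[(G/K)^\sigma]$ has $k[H/K^\sigma]$ as a direct summand. So $\Hom_H(\T^0(M),\pi)$ is nonzero. It is finite-dimensional, as $\T^0(M)$ is finitely generated and $\pi$ is admissible.

Conjugation by $\sigma$ preserves $Z_M$, and we put $A=Z_M^\sigma$. By Theorem \ref{DHKM} and Noether's theorem on invariants, $A$ is a finitely generated $k$-algebra, and the invariants of $M$ under any compact open subgroup of $G$ are finitely generated over $A$. The algebra $A$ acts on $M$ by $\tG$-endomorphisms, and hence acts on $\Hom_H(\T^0(M),\pi)$. Choose an eigenvector, with eigencharacter $\chi:A\to k$. It exhibits as a quotient of $\T^0(M)$ the simple module $S$ given by $\pi$ with $A$ acting through $\chi$.

Let $z_1,\dots,z_m$ generate $\ker\chi$. Put $M_0=M$, and let $M_j$ be the cone of $z_j$ on $M_{j-1}$, so that $M_m$ is a Koszul complex. Each $\T^*(M_j)$ is finitely generated over $H$ by Proposition \ref{tate fg}, and the long exact sequence gives an embedding
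\[
\T^*(M_{j-1})/z_j\T^*(M_{j-1})\hookrightarrow\T^*(M_j)
\]
compatible with $H$ and $A$. By Lemma \ref{artin rees} and induction, $S$ is a subquotient of $\T^*(M_m)$.

The cohomology groups of $M_m$ are subquotients of finite direct sums of copies of $M$, and are annihilated by $\ker\chi$. So they are finitely generated and admissible, and hence of finite length. Applying the long exact sequence to the truncations of $M_m$, and then to composition series, we find an irreducible representation $\Pi$ of $\tG$ such that $\pi$ is a constituent of $\T^*(\Pi)$.

Let $\rho$ be an irreducible $G$-subrepresentation of $\Pi$. If $\rho$ were not fixed by $\sigma$, then $\Pi$ would be induced from $\rho$ and $\T^*(\Pi)$ would vanish. So $\rho$ is fixed, and extends to $\tG$ by Schur's lemma. The $l$-group $\cyc$ has a nonzero fixed vector in $\Hom_G(\rho,\Pi)$, whence $\Pi\cong\rho$. The last claim follows because the Frobenius twist permutes the irreducible representations of $H$.
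\end{proof}

\section{Tate Cohomology in the Natural Characteristic}\label{at p}

In this section only, $l=p$. We allow $G$ to be any $p$-adic Lie group and $\sigma$ any continuous automorphism of order $p$. This includes the groups of the introduction when $F$ has characteristic zero. Coefficients are in $k$, and $C(Y)$ denotes the locally constant $k$-valued functions on a space $Y$.

We use two facts about a $p$-adic analytic pro-$p$ group, from \cite{Laz65} and \cite{Ser65}. First, its Iwasawa algebra is Noetherian. Hence a representation is admissible exactly when its invariants are finite-dimensional, subquotients of admissible representations are admissible, and admissible representations have finite-dimensional cohomology in each degree. Second, if the group is torsion-free then it has finite cohomological dimension.

Fix a $\sigma$-stable torsion-free open pro-$p$ subgroup $K$ of $G$, of cohomological dimension $d$, and put $\Gamma=K\rtimes\cyc$ and $L=K^\sigma$. Every nontrivial finite subgroup of $\Gamma$ has order $p$.

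\begin{lemma}\label{stalks}
Let $\Gamma$ act continuously on a profinite set $Y$, and let $N$ be a $\Gamma$-equivariant $C(Y)$-module. For $y\in Y$, write $\Gamma_y$ for the stabiliser and $N_y$ for the fibre at $y$. Then each map $\HH^n(\Gamma,N)\to\HH^n(\Gamma_y,N_y)$ is surjective. If all the targets vanish, then $\HH^n(\Gamma,N)=0$.
\end{lemma}

\begin{proof}
Let $U$ run over the open and closed $\Gamma$-stable neighbourhoods of the orbit $\Gamma y$. Each $1_UN$ is a direct summand of $N$, and the colimit of these under the projections is $N\otimes_{C(Y)}C(\Gamma y)$. This is the smooth induction of $N_y$ from $\Gamma_y$ (\cite{BZ76}, Proposition 2.23). Cohomology commutes with filtered colimits, so Shapiro's lemma gives
\[
\HH^n(\Gamma_y,N_y)=\varinjlim_U\,1_U\HH^n(\Gamma,N).
\]
The first claim follows. If all these colimits vanish, then any given class is killed by $1_U$ for finitely many sets $U$ that cover $Y$, and so is zero.
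\end{proof}

\begin{lemma}\label{vanishing}
Let $M$ be a representation of $\Gamma$ that is free over every subgroup of order $p$. Then $\HH^n(\Gamma,M)=0$ for $n>pd$.
\end{lemma}

\begin{proof}
Take an injective resolution $I^\bullet$ of the trivial representation of $K$, of length $d$. As $K$ is pro-$p$, each $I^j$ is a direct sum of copies of $C(K)$, and so is a $K$-equivariant $C(K)$-module. The tensor power $E^\bullet=(I^\bullet)^{\otimes p}$ is a resolution of $k$, of length $pd$, by representations of $K^p\rtimes\Z/p$. Each of its terms is an equivariant $C(Y)$-module, where $Y=K^p$.

Embed $\Gamma$ in $K^p\rtimes\Z/p$ by sending $x\in K$ to $(\sigma^{-j}(x))_j$ and $\sigma$ to the cyclic shift. Then $K$ acts freely on $Y$, so each $\Gamma_y$ has order $1$ or $p$. The fibres $M\otimes E^j_y$ are therefore free over $\Gamma_y$. By Lemma \ref{stalks}, $M\otimes E^j$ has no cohomology in positive degrees. Thus $M\otimes E^\bullet$ is a $\Gamma$-acyclic resolution of $M$ of length $pd$.
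\end{proof}

\begin{proposition}\label{surjective}
For every representation $\Pi$ of $\Gamma$ and every $n>pd$, the restriction map $\HH^n(\Gamma,\Pi)\to\HH^n(L\times\cyc,\Pi)$ is surjective.
\end{proposition}

\begin{proof}
Let $Y=\{s\in K\sigma: s^p=1\}$. This is a profinite set on which $\Gamma$ acts by conjugation, and every subgroup of order $p$ has a generator in $Y$. If $s,s'\in Y$ commute, then $s^{-1}s'$ is a torsion element of $K$, so $s=s'$. Hence $\langle s\rangle$ acts freely on $Y\setminus\{s\}$.

As an $\langle s\rangle$-module, the quotient $C(Y)/k$ by the constant functions is isomorphic to the space of functions in $C(Y)$ vanishing at $s$. This is a directed union of free modules, and so is free. Lemma \ref{vanishing} therefore applies to $\Pi\otimes(C(Y)/k)$, and shows that
\[
\HH^n(\Gamma,\Pi)\longrightarrow\HH^n(\Gamma,\Pi\otimes C(Y))
\]
is surjective for $n>pd$. Now apply Lemma \ref{stalks} to $\Pi\otimes C(Y)$ at the point $\sigma$. The stabiliser is $L\times\cyc$, the fibre is $\Pi$, and the composite of the two surjections is restriction.
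\end{proof}

\begin{theorem}\label{natural}
If $\Pi$ is an admissible representation of $G\rtimes\cyc$ over $k$, then $\T^0(\Pi)$ and $\T^1(\Pi)$ are admissible representations of $G^\sigma$.
\end{theorem}

\begin{proof}
Each $\HH^n(\Gamma,\Pi)$ is finite-dimensional. By Proposition \ref{surjective}, so is $\HH^n(L\times\cyc,\Pi)$ for $n>pd$.

Let $J^\bullet$ be an injective resolution of $\Pi$ as a representation of $L\times\cyc$. Then $(J^\bullet)^\sigma$ is a complex of injective representations of $L$ with cohomology $\HH^*(\cyc,\Pi)$, and its $L$-invariants compute $\HH^*(L\times\cyc,\Pi)$. Any complex of injectives is homotopy equivalent to a minimal one, that is, one in which the cocycles are essential in each term (\cite{Kra05}, Appendix B). Let $I^\bullet$ be such a complex for $(J^\bullet)^\sigma$.

The socle $(I^n)^L$ then consists of cocycles, so $(I^n)^L\cong\HH^n(L\times\cyc,\Pi)$. Since $L$ is a $p$-adic analytic pro-$p$ group, $I^n$ is admissible for $n>pd$, and so is its subquotient $\HH^n(\cyc,\Pi)$. For $n>0$ this subquotient is $\T^n(\Pi)$. As $L$ is open in $G^\sigma$, it remains only to take one such $n$ of each parity.
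\end{proof}

\section{Finite Generation of Ext Algebras}\label{ext algebras}

We return to $l\neq p$, with $G$ reductive and $R$ any Noetherian $\Z_l$-algebra. To apply Theorem \ref{generation} to $\Ext$, we need operators that act on the whole derived category and are sufficiently nontrivial on each compact open subgroup. We obtain them by the method of Quillen \cite{Qui71}.

Fix a closed embedding $G\subseteq\GL_n(F)$ and an embedding $\iota:\overline{\mathbb F}_p^\times\to\mathbb C^\times$. If $g$ lies in a compact subgroup of $G$, its eigenvalues $\lambda_1,\dots,\lambda_n$ are units, and we put $\beta(g)=\sum_j\iota(\bar\lambda_j)$, where the bar denotes reduction to the residue field. A compact open subgroup $K$ stabilises a lattice in $F^n$, so by Green's theorem on Brauer lifts (\cite{Gre55}, Theorem 1) $\beta|_K$ is a virtual character of a finite quotient of $K$.

\begin{definition}
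For $1\leq i\leq n$, let $c_i(K)\in\HH^{2i}(K,\Z_l)$ be the $i$th Chern class of $\beta|_K$.
\end{definition}

These classes are compatible with restriction and with conjugation in $G$, because $\beta$ is.

\begin{lemma}\label{classes}
There are an integer $e\geq1$ and classes $\theta_i\in\HH^{2ie}(G,\Z_l)$, for $1\leq i\leq n$, such that $\theta_i$ restricts to $c_i(K)^e$ on every compact open subgroup $K$.
\end{lemma}

\begin{proof}
Replace $X$ by its barycentric subdivision, so that $G$ preserves an ordering of the vertices of each simplex. With the Alexander--Whitney product, $\Hom_G(C_\bullet(X),C^\infty(G^{\bullet+1},\Z_l))$ is a dg algebra computing $\HH^*(G,\Z_l)$. Filtering by skeleta gives a multiplicative spectral sequence
\[
E_1^{s,t}=\prod_\tau\HH^t(G_\tau,\Z_l)\ \Longrightarrow\ \HH^{s+t}(G,\Z_l),
\]
where $\tau$ runs over representatives of the finitely many orbits of $s$-simplices. Each $G_\tau$ has an open normal pro-$p$ subgroup, so some power $l^a$ annihilates all the terms with $t>0$.

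Let $x=(c_i(G_v))_v\in E_1^{0,2i}$. The classes at the vertices of a simplex $\tau$ all restrict to the same even class $c_i(G_\tau)$. Hence $d_1x=0$, and $x$ is central in $E_1$. Replace $x$ by a power of degree greater than $\dim X$, so that every differential on it that can be nonzero lands in a row with $t>0$. If $x$ survives to $E_r$, then
\[
d_r(x^{l^a})=l^ax^{l^a-1}d_rx=0.
\]
Since $d_r=0$ for $r>\dim X$, some power of $x$ is a permanent cycle, and we may use the same exponent $e$ for every $i$. A class $\theta_i$ lifting it has the required restriction to each vertex stabiliser. Every compact open subgroup lies in one of these.
\end{proof}

By the derived tensor product, each $\theta_i$ defines a natural transformation from the identity of $D^b(G)$ to a shift, compatibly with restriction to open subgroups. For a finitely generated representation $N$, we thus obtain a cohomological functor $\Ext^*_G(-,N)$ with values in graded modules over
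\[
A_N=Z_N[\theta_1,\dots,\theta_n].
\]
This is a polynomial ring over $Z_N$, and so is Noetherian by Theorem \ref{DHKM}.

\begin{lemma}\label{ext of induced}
Let $K$ be compact open, and let $V$ be a representation of $K$ that is finitely generated and projective over $R$. Then $\Ext^*_G(\ind_K^GV,N)$ is a finitely generated $A_N$-module.
\end{lemma}

\begin{proof}
Let $K_1$ be an open normal pro-$p$ subgroup of $K$ acting trivially on $V$. The module $B=\Hom_R(V,N^{K_1})$ is finitely generated over $Z_N$ by Theorem \ref{DHKM}. Frobenius reciprocity identifies our $\Ext$ group with $\HH^*(K/K_1,B)$, on which $\theta_i$ acts by cup product with $c_i(K)^e$. Restriction embeds it in $\HH^*(S,B)$, where $S$ is a Sylow $l$-subgroup of $K$. So it suffices to treat this last module.

The group $S$ is finite of order prime to $p$, so $\beta|_S$ is the character of a genuine representation of dimension $n$. It is faithful, because the elements of $S$ are semisimple and reduction is injective on roots of unity of $l$-power order. We now use Venkov's argument \cite{Ven59} for the finite generation theorem of \cite{Eve61}. The fibration $U(n)/S\to BS\to BU(n)$ has a spectral sequence with second page
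\[
\Z[c_1,\dots,c_n]\otimes\HH^*(U(n)/S,B),
\]
where $B$ is viewed as a local system. As $U(n)/S$ is a compact manifold, this page is finitely generated over $Z_N[c_1,\dots,c_n]$. Hence so is $\HH^*(S,B)$, which is then also finitely generated over $Z_N[c_1^e,\dots,c_n^e]$.
\end{proof}

\begin{theorem}\label{ext}
Suppose that $R$ is regular, for example a field or $\Z_l$. For all finitely generated representations $M$ and $N$ of $G$, the graded $A_N$-module $\Ext^*_G(M,N)$ is finitely generated.
\end{theorem}

\begin{proof}
As $A_N$ is Noetherian, the objects $M$ with this property form a thick subcategory of $D^b(G)$. Let $V$ be a representation of a compact open subgroup that is finitely generated over $R$. It factors through a finite quotient, so by regularity it has a finite resolution by representations that are finitely generated and projective over $R$. By Lemma \ref{ext of induced}, our subcategory thus contains every finitely induced representation. We conclude by Theorem \ref{generation}.
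\end{proof}

\begin{corollary}\label{derived hecke}
Let $M$ be finitely generated. Suppose either that $R$ is regular, or that $M=R[G/K]$ for a compact open subgroup $K$. Then $\Ext^*_G(M,M)$ is a finitely generated module over a central subalgebra of finite type over $R$. In particular it is a finitely generated $R$-algebra, and is left and right Noetherian.
\end{corollary}

\begin{proof}
The image of $A_M$ is central, since it comes from natural transformations of even degree. Apply Theorem \ref{ext} in the first case and Lemma \ref{ext of induced} in the second.
\end{proof}

The second case is that of the derived Hecke algebras of \cite{Ven19}, including those with coefficients in $\Z/l^r$. The first contains the cohomology of the dg Schur algebras of \cite{Ber24,Ber25}.

\end{document}
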